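# Mixing of the Glauber–Misanthrope process at the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Glauber–Misanthrope process, which includes the Glauber–Exclusion process, on the $d$-dimensional torus in the diffusive scaling. We assume that the reaction term $R$ has a unique zero and that this zero is degenerate. The rates need not be attractive, reversible or small. We prove that mixing is governed by a one-dimensional diffusion with drift $R+N^{-2}R_1$, where $R_1$ is explicit but invisible in the hydrodynamic limit. For a cubic zero and particle–hole symmetric rates, the mixing time has order $N^{d/2}$ when $d\le4$, with an explicit limit profile and no cutoff. When $d\ge5$, a sign computed from $R_1$ decides between cutoff at a time of order $N^2\log N$ and mixing that is at least stretched-exponentially slow. Without the symmetry, cutoff can occur at a time of order $N^{4/3}\log N$ in every dimension $d\ge3$.

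## 1. Introduction

De Masi, Ferrari and Lebowitz [5] superposed a spin-flip dynamics with an exclusion process accelerated by $N^2$. They showed that the hydrodynamic limit is $\partial_t\rho=\Delta\rho+R(\rho)$. The process is generally not reversible and its invariant measure is unknown. A basic question is how far $R$ determines the mixing time.

Tran [16] calls the temperature *high* if $R$ has a unique zero with negative derivative, *critical* if the zero is unique and the derivative vanishes, and *low* if there are several zeros. The usual prediction, recorded in [16], is logarithmic mixing with cutoff, at most polynomial mixing, and exponentially slow mixing, respectively.

At high temperature and for attractive rates, Tanaka and Tsunoda [15] obtained a logarithmic bound when $R'<0$ everywhere. Tran [16] proved cutoff in dimensions one and two using information percolation [12]. Rameh [14] allowed several particles per site and a misanthrope perturbation, and proved cutoff in dimension one when refresh updates dominate. At low temperature, Tsunoda [18] proved exponentially slow mixing in dimension one for potentials with several wells.

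At the critical temperature, the order of the mixing time is known for the mean-field Ising model [6, 9]. To our knowledge it was not known for the present model in any dimension. The closest results concern fluctuations. Dagallier and Landim [4] proved that the density of a one-dimensional model converges to a diffusion with cubic drift, provided the reaction is weak or a conjectured log-Sobolev inequality holds. Cardoso, Landim and Tsunoda [3] obtained the stationary fluctuations, again in dimension one and for weak reaction.

***Our contribution.*** We analyse critical mixing in every dimension, for arbitrary positive local rates. For a cubic zero, the predicted polynomial bound holds when $d\le4$ and fails in general when $d\ge5$. As soon as $d\ge3$, the function $R$ determines neither the order of the mixing time nor the presence of cutoff. At the critical point itself, we also remove the weak-reaction assumption from the limit theorem of [3] for the total density, and extend that theorem to $d\le 4$.

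### 1.1. Our model

Fix $d,\kappa\ge1$ and put $n=\kappa N^d$. The Glauber–Misanthrope process (GM) evolves on $\{0,\dots,\kappa\}^{\mathbb T_N^d}$ as follows.

- A particle jumps from $x$ to a neighbour $y$ at rate $\eta(x)(\kappa-\eta(y))\,[N^2+\tilde b(\eta(x),\eta(y))]$.
- A particle is created at $x$ at rate $(\kappa-\eta(x))\,c_+(\eta(x+\cdot))$.
- A particle is removed from $x$ at rate $\eta(x)\,c_-(\eta(x+\cdot))$.

The function $\tilde b\ge0$ and the local functions $c_\pm>0$ are arbitrary and independent of $N$. The Glauber–Exclusion process is the case $\kappa=1$, $\tilde b=0$.

Let $d_N(t)$ be the total variation distance to equilibrium at time $t$, maximised over initial states, and let $T^N_{\rm mix}(\varepsilon)=\inf\{t:d_N(t)\le\varepsilon\}$. The density is $M=n^{-1}\sum_x\eta(x)$. Writing $\mathbb E_\rho$ for the product of Binomial$(\kappa,\rho)$ laws, the reaction term is the polynomial
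$$R(\rho)=\kappa^{-1}\mathbb E_\rho[(\kappa-\eta(0))c_+-\eta(0)c_-].$$
We assume throughout that the temperature is critical. Since $R(0)>0>R(1)$, this means that $R$ has a unique zero $\rho_*$ in $[0,1]$ and that
$$R(\rho_*+u)=-au^p+O(u^{p+1}),\qquad a>0,\quad p\ge3\text{ odd}.$$
We set $\sigma^2=\kappa^{-1}\mathbb E_{\rho_*}[(\kappa-\eta(0))c_++\eta(0)c_-]$.

### 1.2. Main results

For $d\ge3$, short-range correlations add a term $N^{-2}R_1$ to the reaction, where $R_1$ is the polynomial defined in (2.3). For $d\le2$ we put $R_1=0$. Let
$$h=R_1(\rho_*),\qquad \theta=R_1'(\rho_*),\qquad d_c=\frac{2(p+1)}{p-1}.$$
Thus $d_c=4$ for a cubic zero. Particle–hole symmetry forces $h=0$.

**Theorem 1.1 (Limit profile, no cutoff).** *Assume $h=0$ and $d\le d_c$, which is automatic for $d\le2$. Let $T=n^{(p-1)/(p+1)}$ and $\vartheta=\theta\kappa^{2/d}\mathbf 1_{d=d_c}$. Let $\mathsf P_t$ be the semigroup of the diffusion*
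$$dY_t=(-aY_t^p+\vartheta Y_t)\,dt+\sigma\,d\mathsf B_t,\tag{1.1}$$
*where $\mathsf B$ is a Brownian motion, and let $\varpi(dy)\propto\exp\big(\sigma^{-2}(\vartheta y^2-\frac{2a}{p+1}y^{p+1})\big)dy$ be its invariant law. Then for every $t>0$,*
$$\lim_{N\to\infty}d_N(tT)=\mathcal D(t):=\sup_{y\in\mathbb R}\|\mathsf P_t(y,\cdot)-\varpi\|_{\rm TV}\in(0,1).$$
*In particular $T^N_{\rm mix}(\varepsilon)\asymp T$ for every $\varepsilon\in(0,1)$, and there is no cutoff. Moreover, at equilibrium, $\big(n^{1/(p+1)}(M(\eta_{\lfloor tT\rfloor})-\rho_*)\big)_{t\ge0}$ converges in law to the stationary solution of (1.1).*

**Theorem 1.2 (Cutoff).** *Let $\varepsilon\in(0,1)$.*

*(i) If $d\ge3$ and $h\ne0$, then*
$$T^N_{\rm mix}(\varepsilon)\sim\frac{d/2-1-1/p}{p\,a^{1/p}|h|^{1-1/p}}\;N^{2-2/p}\log N .$$
*(ii) If $d>d_c$, $h=0$ and $\theta<0$, then*
$$T^N_{\rm mix}(\varepsilon)\sim\frac{d-d_c}{2|\theta|}\;N^2\log N .$$

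**Theorem 1.3 (Slow mixing).** *If $d>d_c$, $h=0$ and $\theta>0$, there is $c>0$ such that $T^N_{\rm mix}(\varepsilon)\ge\exp(N^c)$ for every $\varepsilon<1/2$ and all large $N$.*

All these cases occur within the attractive class of [16].

**Proposition 1.4.** *For every $d\ge3$ there are three attractive Glauber–Exclusion processes with the same reaction term $R(\rho)=-a(\rho-\frac12)^3$ and the same $\sigma$, such that $h\neq0$ for the first, $h=0>\theta$ for the second, and $h=0<\theta$ for the third.*

The only case left out is $d>d_c$ with $h=\theta=0$. Theorem 1.3 is only a lower bound. We expect $\log T^N_{\rm mix}\asymp N^{d-d_c}$ there, but do not prove it.

The proof never compares the law of the process with an explicit measure. Instead, it shows that the discrete gradient of any observable, evolved by the semigroup, aligns with the constant vector. Consequently every Lipschitz observable becomes a function of the density, up to its natural fluctuations. Applied to the drift, this gives an autonomous equation for the density. Applied to transition probabilities, it shows that two copies merge once their densities cross.

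The expanded graph and the backward histories come from [5, 14, 16, 17]. The gradient computations follow the Bakry–Émery interpolation [1]; see [13] for the role of Poincaré inequalities at finite times in mixing. Leaving some exchanges unrevealed is an idea used in [14, 16]. Corrections similar to $R_1$ shift the critical value of the stirred contact process [2, 10].

### 1.3. Organisation of the paper

Section 2 contains the graphical constructions. Section 3 deduces the theorems from two propositions on the density. Section 4 computes the corrected reaction term, Section 5 proves the gradient estimates, and Section 6 proves the two propositions. The examples are in Appendix A.

## 2. Preliminaries – Graphical constructions

Constants $c,C$ do not depend on $N$, which is always large. Unless stated otherwise, they may depend on an integer $\tau\ge2$ that is fixed in Section 6.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-N^c}$. We write $U\prec U'$, or $U=O_\prec(U')$, if $|U|\le N^\varepsilon U'$ w.o.p. for every $\varepsilon>0$. The same notation applies to deterministic quantities. Such bounds are uniform in initial laws, sites and times. We write $N^{-\infty}$ for a quantity smaller than every negative power of $N$. Finally,
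$$\alpha_1=N^{-\min(d,2)},\quad \alpha_2=N^{-\min(d,4)},\quad \omega(t)=(1+N^2t)^{-d/2},\quad \omega_1(t)=(1+N^2t)^{-\min(d,2)/2}.$$
On bounded intervals,
$$\int\omega\le\int\omega_1\le C\alpha_1\log N,\qquad \int t\,\omega(t)\,dt\prec\alpha_2.\tag{2.1}$$

### 2.1. The expanded process

Let $V=\mathbb T_N^d\times\mathbb Z_\kappa$, an abelian group of order $n$. The distance between two sites is the distance between their torus coordinates. Edges join sites at distance one, and $B(v,m)$ denotes a ball.

For $\xi\in\Omega=\{0,1\}^V$, let $\xi^v$ be $\xi$ flipped at $v$, and let $\xi^e$ be $\xi$ with the values at the endpoints of $e$ exchanged. Put
$$\nabla_ef(\xi)=f(\xi^e)-f(\xi),\qquad\partial_vf=f|_{\xi_v=1}-f|_{\xi_v=0},\qquad\partial_A=\prod_{v\in A}\partial_v.$$
We extend $f$ multilinearly to $q\in[0,1]^V$ by $f(q)=\nu_q(f)$, where $\nu_q$ is the product measure with means $q$. For a constant profile $\rho$ we write $\bar f(\rho)=\nu_\rho(f)$.

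Let $\eta(x)=\sum_i\xi_{(x,i)}$. For $v=(x,i)$ and $e=\{v,w\}$ with $w=(y,j)$, set
$$c_v=(1-\xi_v)\,c_+(\eta(x+\cdot))+\xi_v\,c_-(\eta(x+\cdot)),\qquad g_v=(1-2\xi_v)c_v,$$
$$b_e=\xi_v(1-\xi_w)\,\tilde b(\eta(x),\eta(y))+\xi_w(1-\xi_v)\,\tilde b(\eta(y),\eta(x)).$$
The *expanded process* $X$, with semigroup $P_t$ and filtration $\mathcal F_t$, has generator
$$\mathcal L=N^2\sum_e\nabla_e+G,\qquad Gf=\sum_vg_v\,\partial_vf+\sum_eb_e\nabla_ef .$$
Its projection $\eta$ is GM, so upper bounds on total variation pass from $X$ to GM. Our lower bounds use only the statistic
$$H=P_1M,$$
which is a function of $\eta$. We may therefore work with $X$.

We have $\mathcal LM=n^{-1}\sum_vg_v$ and, by translation invariance, $\nu_\rho(G\xi_v)=\nu_\rho(g_v)=R(\rho)$. Fix $m\ge1$ such that $c_v$, and $b_e$ for $e\ni v$, depend only on $B(v,m)$.

Write $\xi^\rho_B=\prod_{v\in B}(\xi_v-\rho)$ and $J_\rho(B)=\nu_\rho(G\xi_B^\rho)$. Call $B$ *sparse* if its points are at mutual distance greater than $m$. For sparse $B$ with $|B|\ge2$,
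$$G\xi^\rho_B=\sum_{v\in B}(G\xi_v)\,\xi^\rho_{B\setminus v},\qquad\text{and hence}\qquad J_\rho(B)=0.\tag{2.2}$$
Let $A_t^\infty$ be the image of $A$ under rate-one stirring on $\mathbb Z^d\times\mathbb Z_\kappa$. For $d\ge3$ define
$$R_1(\rho)=\sum_{|A|\ge2}\nu_\rho(\partial_Ag_0)\int_0^\infty\mathbb E\big[J_\rho(A^\infty_t)\big]\,dt.\tag{2.3}$$
The sum is finite, and the integrals converge by (2.2) and Lemma 2.1(b) below. Put $R_N=R+N^{-2}R_1$, and let $\varphi$ be the time-one flow of $\dot\rho=R_N(\rho)$.

### 2.2. Stirring and slow marks

Each edge carries *stirring marks* at rate $N^2$, which exchange the values at its endpoints. Each site and each edge also carries *slow marks* at a fixed rate $\Lambda\ge2\max(\|c_v\|_\infty,\|b_e\|_\infty)$. Every slow mark has an independent uniform variable $U$.

A slow mark on $e$ performs the exchange if $U\le b_e/\Lambda$. A slow mark at $v$ sets the value to $1$ if $U\le\xi_v+g_v/\Lambda$, and to $0$ otherwise. In particular, with probability bounded below, it forces the value $1$ whatever the configuration.

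Let $Z_t^v$ and $A_t$ be the images of a site $v$ and of a set $A$ under the stirring marks. Let $K_t=e^{tN^2\Delta_V}$ be the kernel of $Z^v_t$. For bounded $t$, and $v,w$ at bounded distance, we use the standard random walk bounds
$$\max K_t\le C\omega(t),\qquad\sum_z|K_t(v,z)-K_t(w,z)|\le \frac{C}{\sqrt{1+N^2t}},\qquad \min K_{1/2}\ge \frac cn.\tag{2.4}$$
The next lemma follows from the classical integration by parts formula for stirring [11, Chapter VIII].

**Lemma 2.1.** *Let $t$ be bounded and $v\ne w$.*

*(a) $\mathbb E[\psi(Z^v_t)\psi(Z^w_t)]\le K_t\psi(v)\,K_t\psi(w)$ for every $\psi:V\to\mathbb R$.*

*(b) $\max_z\mathbb P(Z_t^v-Z_t^w=z)\le C\omega(t)$. For rate-one stirring on the infinite graph, the bound is $C(1+t)^{-d/2}$ for all $t$.*

*(c) The positions at time $t$ of $k$ distinct stirred particles, and those of $k$ independent walks with the same starting points, are within total variation distance $Ck^2\omega_1(t)\log N$.*

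*Proof.* Write $Z^i=Z^{v_i}$ and $\psi_i^s=K_{t-s}\psi_i$. Differentiating $\mathbb E\prod_i\psi_i^s(Z_s^i)$ shows that $\mathbb E\prod_i\psi_i(Z^i_t)-\prod_iK_t\psi_i(v_i)$ equals
$$-N^2\int_0^t\sum_{i<j}\mathbb E\Big[\mathbf 1_{Z^i_s\sim Z^j_s}\prod_{l\in\{i,j\}}\big(\psi^s_l(Z_s^i)-\psi^s_l(Z_s^j)\big)\prod_{l\ne i,j}\psi^s_l(Z_s^l)\Big]ds .$$
This gives (a). For (b), apply (a) to the indicator of $\{x,x+z\}$ and sum over $x$, which gives the bound $4\max K_t$.

For (c), take the $\psi_i$ to be indicators of points and sum the absolute values. By (b) and (2.4), the result is at most
$$Ck^2N^2\int_0^t\frac{\omega(s)\,ds}{1+N^2(t-s)}\le Ck^2\omega_1(t)\log N.\qquad\square$$

### 2.3. The history and its idealised version

To compute $X_t$ on a set $A$, place a *datum* at each site of $A$ and run time backward. Data follow the stirring. A datum at $v$ that meets a slow mark, at $v$ or on an incident edge, is replaced by data on $B(v,m)$.

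We realise this history from the stirring and an independent forest rooted at $A$. Each individual of the forest *rings* at rate $(1+2d\kappa)\Lambda$. It is then replaced by children indexed by the offsets in $B(0,m)$. A ring carries the type of the slow mark and its uniform variable. Given values on the leaves at time $t$, the update rules assign values to the roots.

A ring of a datum is a *collision* if another datum lies within distance $m$. Two conventions apply at collisions:

- A child born on an occupied site is discarded together with its descendants.
- A mark on an edge joining two data counts only if it comes from the datum with the smaller label. Otherwise only the child at offset $0$ is kept.

The data thus occupy distinct sites and form a subforest. If there is no collision, $X_t|_A$ is obtained by giving each leaf the value of $X_0$ at its position.

In the *idealised history*, all individuals move as independent walks and none is discarded. For a deterministic initial state $\xi$, the root values are then independent. By conditioning on the first event, their means $\Phi_t\xi$ are given by the flow $\Phi_t$ of
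$$\dot q_v=N^2\Delta_Vq(v)+(G\xi_v)(q),\qquad q\in[0,1]^V.\tag{2.5}$$
Duhamel's formula and (2.4) show that $\Phi_t\xi$ varies by at most $C/(N\sqrt t)$ on each $B(v,m)$. Hence
$$\big|(G\xi_v)(\Phi_t\xi)-R(\Phi_t\xi(v))\big|\le \frac{C}{N\sqrt t},\qquad t\le\tau.\tag{2.6}$$
The expected number of idealised leaves at a given site at time $1$ is at most $C/n$, so
$$|\Phi_1\xi(v)-\Phi_1(\xi^w)(v)|\le C/n.\tag{2.7}$$

The size of each tree at a bounded time has an exponential tail. A forest with polylogarithmically many roots therefore has polylogarithmic size, outside an event of probability $N^{-\infty}$. We discard this event without further comment.

## 3. Proof of the theorems

Put $\delta=N^{-1/(5p)}$, $k_0=\lceil2N^{1/4}\rceil$ and $H_k=H(X_k)$. Define $\zeta_{k+1}=H_{k+1}-\mathbb E[H_{k+1}\mid\mathcal F_k]$, and define $r_k$ by
$$H_{k+1}=\varphi(H_k)+r_k+\zeta_{k+1}.\tag{3.1}$$
Below, $X$ and $X'$ are two copies of the process, with arbitrary initial laws and arbitrarily coupled. We write $\Delta U=U-U'$ for the difference of a quantity between the two copies. The following propositions are proved in Section 6.

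**Proposition 3.1 (Evolution of the density).** *Let $k\ge k_0$.*

*(a) We have $\mathbb P(|\zeta_{k+1}|>sn^{-1/2}\mid\mathcal F_k)\le Ce^{-cs}$ and $M(X_{k+1})-H_k\prec n^{-1/2}$. Moreover, w.o.p., $|H_k-\rho_*|\le\delta$ and $n\,\mathbb E[\zeta_{k+1}^2\mid\mathcal F_k]=\sigma^2+o(1)$.*

*(b) We have $r_k\prec\alpha_2$ and $\Delta r_k\prec\alpha_2|\Delta H_k|+\alpha_1n^{-1/2}+n^{-1}$.*

*(c) From the full configuration, $H_{k_0}-\rho_*\ge cN^{-1/(4p-4)}$ w.o.p. From the empty configuration, the same holds for $\rho_*-H_{k_0}$.*

**Proposition 3.2 (Merging).** *For $k,t\ge k_0$, uniformly in $f:\Omega\to[0,1]$,*
$$P_tf(X_k)-P_tf(X'_k)\prec\delta^{1/4}\big(1+\sqrt n\,|\Delta H_k|\big).$$

**Lemma 3.3.** *Let $k_0\le k_1<k_2\le N^3$, and let the two copies evolve independently after time $k_1$. For $t\ge k_2+k_0$, the total variation distance between the laws of $X_t$ and $X'_t$ is at most*
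$$\mathbb P\big(\Delta H_k\text{ keeps a strict sign for }k_1\le k\le k_2\big)+o(1).$$

*Proof.* Let $S$ be the first $k>k_1$ with $\Delta H_{k-1}\Delta H_k\le0$. Within distance $\delta$ of $\rho_*$ we have $\varphi'=1+o(1)$. Proposition 3.1 therefore gives
$$|\Delta H_k-\Delta H_{k-1}|\le\tfrac12|\Delta H_{k-1}|+O_\prec(n^{-1/2}).$$
Thus $\Delta H_S\prec n^{-1/2}$ on $\{S\le k_2\}$. Now use the Markov property at $S$ and Proposition 3.2, with a union bound over the value of $S$. $\square$

### 3.1. The rescaled density

Choose a scale $u_N$ and a drift $\mathsf b$ as follows.

| Case | $u_N$ | $\mathsf b(y)$ |
|---|---|---|
| Theorem 1.1 | $n^{-1/(p+1)}$ | $-ay^p+\vartheta y$ |
| Theorem 1.2(i) | $N^{-2/p}$ | $-ay^p+h$ |
| Theorems 1.2(ii) and 1.3 | $N^{-2/(p-1)}$ | $-ay^p+\theta y$ |

Set
$$T=u_N^{1-p},\qquad s_N=(nu_N^{p+1})^{-1/2},\qquad y_k=\frac{H_k-\rho_*}{u_N},\qquad W_k=\sum_{k_0<j\le k}\frac{\zeta_j}{u_N}.$$
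In all cases $N^{1/2}\le T\le CN^2$ and $\alpha_2\le N^{-c}u_N^p$. Also $\varphi(\rho)-\rho=(1+o(1))R_N(\rho)$ for $|\rho-\rho_*|\le\delta$. So for $k\ge k_0$, w.o.p.,
$$y_{k+1}-y_k=\frac{\mathsf b(y_k)+o(1)(1+|y_k|^p)}T+W_{k+1}-W_k,\tag{3.2}$$
and the martingale increment has conditional variance $(\sigma^2+o(1))s_N^2/T$. This variance is always at most $Cs_N^2/T$. By Bernstein's inequality for martingales, the oscillation of $W$ over $\lceil T\rceil$ steps is $O_\prec(s_N)$.

Fix $s>0$ and $L\ge1$, and suppose $|W_k|\le L$ for $k\le sT$. Then $z_k=y_k-W_k$ satisfies $|z_{k+1}|\le|z_k|-c|z_k|^p/T$ when $|z_k|\ge CL$, and it moves by $O(1/T)$ otherwise. Hence, outside an event of probability $e^{-N^c}$ and for any initial state,
$$\max_{k\le sT}|W_k|\le L\quad\Longrightarrow\quad|y_{\lfloor sT\rfloor}|\le C\big(L+s^{-1/(p-1)}\big).\tag{3.3}$$

Finally, $u_N\le N^{-1/(p+1)}$. By Proposition 3.1(c), $y_{k_0}\to+\infty$ from the full configuration and $y_{k_0}\to-\infty$ from the empty one.

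### 3.2. Proof of Theorem 1.1

Here $s_N=1$. By (3.3) and Doob's inequality, $y_{\lfloor sT\rfloor}$ is tight for each $s>0$, uniformly in the initial law.

In (3.2), the drift and the variance converge locally uniformly to those of the well-posed equation (1.1), and the largest jump vanishes in $L^2$. The diffusion approximation theorem [7, Theorem 7.4.1] therefore applies. If $k_1\ge k_0$ and $y_{k_1}$ converges in law, then $(y_{k_1+\lfloor tT\rfloor})_{t\ge0}$ converges to the solution of (1.1). Two copies evolving independently converge to solutions driven by independent Brownian motions.

At equilibrium, every limit law of $y_0$ is thus invariant for (1.1), and so equals $\varpi$. Together with Proposition 3.1(a), this proves the last assertion of the theorem.

The diffusion has a positive, jointly continuous transition density. For each $t>0$ the laws $\mathsf P_t(y,\cdot)$, $y\in\mathbb R$, are tight, by the argument for (3.3). It follows that $\mathcal D$ is continuous and smaller than $1$ on $(0,\infty)$, with $\mathcal D(0+)=1$ and $\mathcal D(\infty)=0$. It is positive because a self-adjoint semigroup is injective.

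*Lower bound.* Start from equilibrium conditioned on $y_0\in I$, where $I$ is an interval. This event has probability bounded below. By lower semicontinuity of total variation,
$$\liminf_N d_N(tT)\ge\|\varpi(\cdot\mid I)\mathsf P_t-\varpi\|_{\rm TV}.$$
Shrinking $I$ to an arbitrary point gives the lower bound $\mathcal D(t)$.

*Upper bound.* Start $X$ from any sequence of states and let $X'$ be stationary. Fix $s<t/2$ and put $k_1=\lfloor(t-s)T\rfloor$. Along a subsequence, $y_{\lfloor sT\rfloor}$ converges in law. Then $y_{k_1}$ converges to a law $\mu$ with $\|\mu-\varpi\|_{\rm TV}\le\mathcal D(t-2s)$.

Couple $X_{k_1}$ and $X'_{k_1}$ so that $(y_{k_1},y'_{k_1})$ converges to a maximal coupling of $\mu$ and $\varpi$. Then run the copies independently. If two independent solutions of (1.1) start at the same point, their difference immediately takes both signs. By Lemma 3.3 and $k_0=o(T)$, we get $\limsup_N d_N(tT)\le\mathcal D(t-2s)$. Let $s\to0$. $\square$

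### 3.3. Proof of Theorem 1.2

Now $\mathsf b$ has a unique zero $y_*$, and we put $\lambda=-\mathsf b'(y_*)>0$.

- In case (i), $\lambda=pa^{1/p}|h|^{1-1/p}$ and $s_N\asymp N^{-(d/2-1-1/p)}$.
- In case (ii), $\lambda=|\theta|$ and $s_N\asymp N^{-(d-d_c)/2}$.

In both cases we must prove cutoff at time $\lambda^{-1}T\log(1/s_N)$.

Since $s_N\le N^{-c}$, on bounded sets and for $O(T)$ steps the sequence $y_k$ follows $\dot y=\mathsf b(y)$ up to $o(1)$, w.o.p. Combine this with (3.3) and the Markov property. For any neighbourhood of $y_*$, there is $L$ such that $y_k$ lies in it w.o.p. for each $k\ge k_1:=\lceil LT\rceil$.

Let the two copies be independent and fix a small $\gamma>0$. For bounded $y$,
$$\varphi'(\rho_*+u_Ny)=1+\frac{\mathsf b'(y)+o(1)}{T}.$$
Since $d\ge3$ and $T\le N^2$, we also have $\alpha_2T\le N^{-1}$ and $\alpha_1+n^{-1/2}\le 2N^{-1/2}T^{-1/2}$. Take $L$ large. Proposition 3.1(b) then gives, w.o.p. for $k_1\le k\le N^3$,
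$$\Delta y_{k+1}=\Big(1-\frac{\lambda_k}T\Big)\Delta y_k+e_k+\Delta(W_{k+1}-W_k),\tag{3.4}$$
where $\lambda_k$ and $e_k$ are adapted, $|\lambda_k-\lambda|\le\gamma$ and $|e_k|\le N^{-c}s_N/T$.

*Lower bound.* Start $X$ from the full configuration and let $X'$ be stationary. We have $y_{k_0}\to\infty$, and the differential equation does not reach $y_*$ in finite time. On the other hand $y'_{k_1}\to y_*$. So $\Delta y_{k_1}\ge c(L)>0$ with probability tending to one.

Solving (3.4) and summing by parts gives, w.o.p., whenever $\Delta y_k\ge0$,
$$\Delta y_{k+j}\ge e^{-\lambda-2\gamma}\Delta y_k-N^\gamma s_N,\qquad j\le\lceil T\rceil .$$
Thus $\Delta y_k>0$ with probability tending to one, up to the time
$$\frac{T}{\lambda+2\gamma}\big(\log(1/s_N)-2\gamma\log N\big).$$
If the laws of two independent variables $y,y'$ have a common part of mass $\beta$, then $\mathbb P(y\le y')\ge\beta^2/2$. Hence $d_N\to1$ at that time.

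*Upper bound.* Start $X$ anywhere and let $X'$ be stationary. In (3.4), replace $(\lambda_k,e_k)$ by $(\lambda,0)$ whenever the stated bounds fail, and truncate $\Delta y_{k_1}$ to $[-1,1]$. This changes nothing w.o.p. The modified sequence satisfies
$$\mathbb E(\Delta y_{k+1})^2\le\Big(1-\frac{2(\lambda-2\gamma)}T\Big)\mathbb E(\Delta y_k)^2+\frac{Cs_N^2}T.$$
Therefore $\Delta y_{k_2}/s_N$ is tight at $k_2=k_1+\lceil T\log(1/s_N)/(\lambda-2\gamma)\rceil$.

Fix $L'>0$. During the next $L'T$ steps, as long as $\Delta y_k$ keeps its sign $\pm$,
$$0<|\Delta y_k|\le|\Delta y_{k_2}|\pm\Delta(W_k-W_{k_2})+o(s_N).$$
On the time scale $T$, the martingale $\Delta(W_k-W_{k_2})/s_N$ converges to a Brownian motion of variance $2\sigma^2$. So the probability of no sign change vanishes as $N\to\infty$ and then $L'\to\infty$. Apply Lemma 3.3 and let $\gamma\to0$. $\square$

### 3.4. Proof of Theorem 1.3

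Again $s_N\le N^{-c}$. Take $c'>0$ small. By a union bound, w.o.p., (3.2) holds for all $k_0\le k\le 2e^{N^{c'}}$, and $W$ oscillates by $o(1)$ on each window of $\lceil T\rceil$ steps in this range.

Since $\theta>0$, the drift $\mathsf b$ is bounded below by a positive constant on some interval inside $(0,\infty)$. On the event above, $y_k$ cannot cross this interval downward. So $y_k$ stays positive from the full configuration. Symmetrically, it stays negative from the empty one. Hence $d_N(e^{N^{c'}})\ge\frac12-o(1)$. $\square$

## 4. Density profile and correlation control

### 4.1. Coupling with the idealised history

Call $f=f_N:\Omega\to\mathbb R$ *tame* if $f=\sum_i\phi_i+O(N^{-\infty})$ uniformly, where each $\phi_i$ depends on at most $\log^CN$ sites and $\sum_i\|\phi_i\|_\infty\le\log^CN$. A tame function satisfies
$$\sum_v\|\partial_vf\|_\infty+\sum_{v,w}\|\partial_v\partial_wf\|_\infty\prec1.$$
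If $f$ is also translation invariant, then $\|\partial_vf\|_\infty\prec1/n$.

Up to an error $N^{-\infty}$ in $C^2$, the function $\bar f$ is a polynomial of polylogarithmic degree. To such polynomials we apply Markov's inequality: $\|Q'\|_\infty\le2(\deg Q)^2\|Q\|_\infty$ on $[0,1]$.

We measure the departure from a flat profile by
$$\mathcal V(\xi)=\|\Phi_1\xi-M(\Phi_1\xi)\|_\infty^2.$$

**Lemma 4.1.** *If $f$ is tame, then so are $P_tf$ and $(P_tf-f\circ\Phi_t)/\omega_1(t)$, uniformly in $t\le\tau$. If $f$ is also translation invariant, there is a tame, translation invariant $f^\sharp$ such that*
$$P_1f=\bar f(H)+\alpha_1f^\sharp+O_\prec(\mathcal V)\qquad\text{uniformly on }\Omega.\tag{4.1}$$

*Proof.* Let $\phi$ be one of the $\phi_i$. Both $P_t\phi$ and $\phi\circ\Phi_t$ are averages of functions of the initial values at the leaves. The averages run over true and idealised histories respectively, and the functions are bounded by $\|\phi\|_\infty$. In particular $P_tf$ is tame.

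Use the same forest for both histories, and let $0=t_0<t_1<\dots$ be its ring times followed by $t$. Couple the positions successively at the times $t_i$. By Lemma 2.1(b) and (c), a mismatch or a collision occurs with conditional probability at most $\log^CN\sum_i\omega_1(t_i-t_{i-1})$.

Rings occur at a polylogarithmic rate. By (2.1), the probability of failure is therefore at most
$$\log^CN\Big(\omega_1(t)+\int_0^\tau\omega_1\Big)\le\omega_1(t)\log^{C'}N.$$
When the coupling succeeds, the two functions of the initial state coincide. This proves the first assertion.

For the second, define $f^\sharp$ by
$$\alpha_1f^\sharp=(P_1f-f\circ\Phi_1)+\big(\bar f(M\circ\Phi_1)-\bar f(H)\big).$$
If $\phi$ depends on $k$ sites, then $\bar\phi(H)$ is the mean of $\phi$ evaluated at the root values of $k$ independent true histories with uniformly chosen roots. The same holds for $\bar\phi(M\circ\Phi_1)$ with idealised histories. The coupling above thus shows that $f^\sharp$ is tame.

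Finally, $\partial_vf$ does not depend on $v$ at a constant profile. The linear term in Taylor's formula therefore vanishes, and $f(q)-\bar f(M(q))\prec\|q-M(q)\|_\infty^2$. Take $q=\Phi_1\xi$. $\square$

### 4.2. The corrected reaction term

**Lemma 4.2.** *Start $X$ from $\nu_\rho$ and let $\rho_t=\mathbb EM(X_t)$. Then*
$$\int_0^2\sup_{\rho\in[0,1]}|\dot\rho_t-R_N(\rho_t)|\,dt\prec\alpha_2.$$

*Proof.* Put $\mathsf v_t(A)=\mathbb E\,\xi_A^{\rho_t}(X_t)$, which vanishes for singletons. Expanding $g_0$ around $\rho_t$ gives
$$\dot\rho_t=R(\rho_t)+\sum_{|A|\ge2}\nu_{\rho_t}(\partial_Ag_0)\,\mathsf v_t(A).\tag{4.2}$$

Since data occupy distinct sites, we may attach independent Bernoulli$(\rho)$ values to the leaves of the forest. Without collisions, the root values then coincide with those computed from the forest alone, which are independent. For a bounded set of roots, a collision has probability $O_\prec(\alpha_1)$, by Lemma 2.1(b). So on any set of bounded cardinality, the law of $X_t$ is within $O_\prec(\alpha_1)$ of $\nu_{\rho_t}$. This settles the case $d\le2$, and we now assume $d\ge3$.

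For $|A|\ge2$ we have $\mathsf v_0(A)=0$, and Duhamel's formula gives
$$\mathsf v_t(A)=\int_0^t\mathbb E\,\mathsf q_{t-r}(A_r)\,dr,\qquad \mathsf q_s(B)=\mathbb E\,G\xi_B^{\rho_s}(X_s)-\dot\rho_s\sum_{v\in B}\mathsf v_s(B\setminus v).$$
If $B$ is not sparse, we use $\mathsf q_s(B)=J_{\rho_s}(B)+O_\prec(\alpha_1)$. For $B=A_r$ this case has probability at most $C\omega(r)$. If $B$ is sparse, then (2.2) gives $J_{\rho_s}(B)=0$ and
$$\mathsf q_s(B)=\sum_{v\in B}\operatorname{Cov}\big(G\xi_v(X_s),\,\xi^{\rho_s}_{B\setminus v}(X_s)\big).$$
We claim that
$$\mathbb E\big[|\mathsf q_s(A_r)|\,;\,A_r\text{ sparse}\big]\prec\alpha_1^2+\int_0^2\omega(r+u)\,du.\tag{4.3}$$

Each covariance involves two families of data, with disjoint root sets $B(v,m)$ and $B\setminus v$. Let $U_1,U_2$ be the two variables computed with the same stirring, but with each family ignoring the other. They equal the true variables unless the two families collide with each other.

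To bound the probability of such a collision, condition on the forest. Fix a ring at time $u$ and one ancestral line in each family. Prolong both lines by the stirring of $A$ during time $r$. Between rings, the difference of their positions is a Markov chain with a symmetric kernel. At rings it is shifted deterministically, and we kill it if it reaches $0$.

None of these operations increases the maximum of its mass function. The longest interval without a shift has length at least $(r+u)/\log^CN$. By Lemma 2.1(b), the two lines are within distance $m$ at time $u$ with probability $O_\prec(\omega(r+u))$. Summing over lines and rings gives the integral in (4.3).

Next, let $U_i^0$ be computed from the forest of family $i$ alone. It is independent of the stirring and of the other forest. Hence
$$\operatorname{Cov}(U_1,U_2)=\operatorname{Cov}(U_1-U_1^0,\,U_2-U_2^0).$$
The variable $U_i-U_i^0$ vanishes unless family $i$ has an internal collision. Condition on both forests and on the stirring up to the previous ring $t_{j-1}$. The ring at $t_j$ is then a collision with probability $O_\prec(\omega(t_j-t_{j-1}))$. So one internal collision has probability $O_\prec(\alpha_1)$, and one in each family has probability $O_\prec(\alpha_1^2)$. This proves (4.3).

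Integrating over $r$ and using (2.1), we obtain
$$\mathsf v_t(A)=\int_0^t\mathbb EJ_{\rho_{t-r}}(A_r)\,dr+O_\prec(\alpha_2).$$
We make three replacements in this formula.

- Replacing $\rho_{t-r}$ by $\rho_t$ costs $C\int r\,\omega(r)\,dr\prec\alpha_2$.
- Replacing $A_r$ by $A^\infty_{N^2r}$ costs $O_\prec(N^{-d})$. Indeed, for $r\le\log^{-3}N$ no particle travels a distance $N/4$, except with probability $N^{-\infty}$. For larger $r$, both expectations are $O_\prec(N^{-d})$.
- Extending the integral to infinity costs $CN^{-2}(1+N^2t)^{1-d/2}$, whose integral over $t\in[0,2]$ is $O_\prec(\alpha_2)$.

Inserting the result in (4.2) produces $N^{-2}R_1(\rho_t)$. $\square$

**Lemma 4.3.** *The functions $\bar H-\varphi$ and $\alpha_1\overline{H^\sharp}$ are $O_\prec(\alpha_2)$ in $C^1[0,1]$.*

*Proof.* By Lemma 4.1, $\dot\rho_t-R_N(\rho_t)$ is a polynomial in $\rho$ of polylogarithmic degree, up to $N^{-\infty}$. Markov's inequality extends Lemma 4.2 to its derivative in $\rho$. Since $\bar H(\rho)=\rho_1$, Gronwall's lemma gives the first claim. It also gives $\rho_2=\varphi(\rho_1)+O_\prec(\alpha_2)$.

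Under $\nu_\rho$, both $\mathbb E\mathcal V$ and $\operatorname{Var}H$ are $O_\prec(1/n)$. This follows from the bounded differences inequality, using (2.7) and $\|\partial_vH\|_\infty\prec1/n$. Integrating (4.1) with $f=H$ against $\nu_\rho$ gives
$$\alpha_1\overline{H^\sharp}(\rho)=\rho_2-\bar H(\rho_1)+O_\prec(1/n)\prec\alpha_2.$$
Markov's inequality bounds the derivative. $\square$

## 5. Gradient estimates

Write $\partial f=(\partial_vf)_{v\in V}$ and let $|\cdot|$ be the Euclidean norm. Let $\partial^\perp f$ be the component of $\partial f$ orthogonal to the constant vectors. Set
$$\Gamma_kf=\sum_{|A|=k}(\partial_Af)^2,\qquad\mathcal E_kf=\sum_e\sum_{|A|=k}(\partial_A\nabla_ef)^2.$$
The function $\nabla_ef$ vanishes when the endpoints of $e$ agree. Hence $|\nabla_ef|\le|\partial_w\nabla_ef|$ for $w\in e$, and $\mathcal E_0\le\mathcal E_1$.

### 5.1. A Poincaré inequality at bounded times

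**Lemma 5.1.** *For $t\le\tau$, at every $\xi\in\Omega$,*
$$\Gamma_1P_tf+\operatorname{Var}_\xi f(X_t)\le CP_t\Gamma_1f,\qquad\Gamma_2P_1f\le CP_1\Gamma_1f,\qquad\Gamma_1P_1f\le C\operatorname{Var}_\xi f(X_1).$$

*Proof.* Put $F_s=P_{t-s}f$ and $U^A_s=\partial_{A_s}F_s(X_s)$. If $eA$ is the image of $A$ under the transposition $e$, then
$$\partial_A\nabla_eF(\xi)=\partial_{eA}F(\xi^e)-\partial_AF(\xi).$$
This is exactly the jump of $U^A$ at a stirring mark. Therefore
$$dU^A_s=-\mathcal C_{A_s}F_s(X_s)\,ds+d(\text{martingale}),\qquad\mathcal C_A=\partial_AG-G\partial_A.\tag{5.1}$$

Let $\xi^B$ be $\xi$ flipped on $B$. The discrete Leibniz rule gives
$$\mathcal C_AF=\sum_{\emptyset\ne B\subset A}\Big[\sum_w\partial_Bg_w\,(\partial_{A\setminus B}\partial_wF)(\xi^B)+\sum_e\partial_Bb_e\,(\partial_{A\setminus B}\nabla_eF)(\xi^B)\Big]+\sum_{e\cap A\ne\emptyset}b_e\,(\partial_A\nabla_eF-\nabla_e\partial_AF).\tag{5.2}$$
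Any function satisfies $\phi(\xi^B)=\sum_{B'\subset B}\pm\partial_{B'}\phi(\xi)$. Also $\nabla_e\partial_AF=(\xi_v-\xi_w)\partial_w\partial_AF$ when $e=\{v,w\}$ and $v\in A$. Since the rates are local, for $k=1,2$,
$$\sum_{|A|=k}(\mathcal C_AF)^2\le C\sum_{j=1}^{k+1}\Gamma_jF+C\sum_{j=1}^k\mathcal E_jF.\tag{5.3}$$

Let $\gamma_k(s)=\mathbb E\,\Gamma_kF_s(X_s)=\sum_{|A|=k}\mathbb E(U_s^A)^2$ and $\mathfrak e_k(s)=\mathbb E\,\mathcal E_kF_s(X_s)$. The quadratic variations in (5.1) contribute at least $N^2\mathfrak e_k+c\gamma_{k+1}$ to $\gamma_k'$, because the flip rates are bounded below. By (5.3) and Young's inequality,
$$\begin{aligned}\gamma_1'&\ge\tfrac12N^2\mathfrak e_1+c\gamma_2-C\gamma_1,\\(\gamma_1+\gamma_2)'&\ge\tfrac12N^2(\mathfrak e_1+\mathfrak e_2)+c\gamma_3-C(\gamma_1+\gamma_2).\end{aligned}\tag{5.4}$$
The first line bounds $\sup_s\gamma_1(s)+\int_0^t(N^2\mathfrak e_1+\gamma_2)$ by $C\gamma_1(t)$. It also gives $\gamma_1(s)\ge c\gamma_1(0)$. For $t=1$, the second line gives $\gamma_2(0)\le C\int_0^1(\gamma_1+\gamma_2)$. Finally, the quadratic variation of $F_s(X_s)$ shows that
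$$c\int_0^t\gamma_1\le\operatorname{Var}_\xi f(X_t)\le C\int_0^t(N^2\mathfrak e_1+\gamma_1).$$
The three inequalities follow. $\square$

The next lemma is a localised form of the Gromov–Milman argument [8].

**Lemma 5.2.** *Let $X_0=\xi$, $t\le\tau$, $\|f\|_\infty\le n$ and $\ell\ge n^{-3}$. Suppose that $\Gamma_1f\le\ell^2$ on a set $E$ that contains $X_t$ w.o.p. Then $f(X_t)-P_tf(\xi)\prec\ell$. If $E=\Omega$, then $\mathbb P(|f(X_t)-P_tf(\xi)|>s\ell)\le Ce^{-cs}$.*

*Proof.* Let $\mu$ be the law of $X_t$, and let $x$ be at least a median of $f$. Put $\phi=\min((f-x)_+,L\ell)$. We have $\Gamma_1\phi\le\ell^2\mathbf 1_{f>x-\ell}$ on $E$, and $\Gamma_1\phi\le nL^2\ell^2$ everywhere. The variance bound of Lemma 5.1, applied to $\phi$, gives
$$\mu(f\ge x+L\ell)\le CL^{-2}\mu(f>x-\ell)+Cn\,\mu(E^c).$$
Take $L$ large and iterate, and then do the same for $-f$. A deviation $s\ell$ from the median has probability at most $Ce^{-cs}+Cn\mu(E^c)$. In particular, the mean and the median differ by $O(\ell)$. $\square$

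### 5.2. Flat configurations

For $L>0$ define the convex set
$$\mathcal G_L=\{q\in[0,1]^V:\ \|K_{\delta^2}q-\rho_*\|_\infty\le L\delta\}.$$
Note that $\delta\ge N^{-1/15}$.

**Lemma 5.3.** *(a) If $X_0=\xi\in\mathcal G_4$ and $t\le\tau$, then w.o.p. $\|K_{\delta^2}X_t-K_{\delta^2+t}\xi\|_\infty\le C\delta^2$.*

*(b) From any initial law, $X_k\in\mathcal G_{1/4}$ w.o.p. for each integer $k\ge N^{1/4}$.*

*(c) Proposition 3.1(c) holds.*

*Proof.* The function $\xi\mapsto K_{\delta^2}\xi(v)$ has $\Gamma_1\le C/(N\delta)\le N^{-c}\delta^4$. By Lemma 5.2, from any deterministic state, $K_{\delta^2}X_t$ is w.o.p. within $\delta^2$ of its mean.

(a) We have $\Phi_{\delta^2}\xi=\rho_*+O(\delta)$. By Gronwall's lemma, $\Phi_s\xi=\rho_*+O(\delta)$ for $\delta^2\le s\le\tau$. For these $s$, Lemma 4.1, (2.6) and $R(\rho_*)=R'(\rho_*)=0$ give $\mathbb E\,G\xi_v(X_s)=O(\delta^2)$. Therefore
$$\mathbb EX_t=K_t\xi+\int_0^tK_{t-s}\,\mathbb E\,G\xi_\cdot(X_s)\,ds=K_t\xi+O(\delta^2).$$

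(b) and (c). Let $q_k=\Phi_1X_k$. Lemma 4.1 at times $1$ and $2$ gives $\mathbb E[q_{k+1}\mid\mathcal F_k]=\Phi_2X_k+O_\prec(\alpha_1)$. By (2.7) and Lemma 5.2,
$$q_{k+1}=\Phi_1q_k+O_\prec(N^{-1/2}).$$
Let $\varphi_0$ be the time-one flow of $R$. The maximum principle for (2.5), together with (2.6), gives w.o.p.
$$\varphi_0(\min q_k)-N^{-2/5}\le q_{k+1}\le\varphi_0(\max q_k)+N^{-2/5}.$$
The map $\varphi_0$ is increasing, and it moves $\rho_*+u$ toward $\rho_*$ by an amount comparable to $|u|^p$. For $1\le k\le k_0$ we have $N^{-2/5}=o(k^{-p/(p-1)})$. By induction, for these $k$,
$$\|q_k-\rho_*\|_\infty\le Ck^{-1/(p-1)}.$$
From the full configuration, the same induction gives $\min q_k-\rho_*\ge ck^{-1/(p-1)}$. The empty configuration is symmetric.

Since $H_k=M(q_k)+O_\prec(\alpha_1)$, this proves (c). Also $K_{\delta^2}X_{k+1}=K_{\delta^2}q_k+O(\delta^2)$ w.o.p., and $N^{-1/(4p-4)}=o(\delta)$. This proves (b) at time $\lceil N^{1/4}\rceil$, and the Markov property extends it to later times. $\square$

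### 5.3. Transport of the gradient

At the critical temperature, the Glauber dynamics has almost no effect on gradients. They are simply carried by the stirring.

**Lemma 5.4.** *For $X_0=\xi\in\mathcal G_4$ and $t\le\tau$,*
$$\sum_v\Big(\partial_vP_tf(\xi)-\mathbb E\big[\partial_{Z_t^v}f(X_t)\big]\Big)^2\le C\delta\,\mathcal N,\qquad\mathcal N:=P_t(\Gamma_1f+\Gamma_2f)(\xi).$$

*Proof.* Keep the notation of Lemma 5.1. Let $\mathfrak a_v=\sum_w\partial_vg_w$. This local function does not depend on $\xi_v$, and $\nu_\rho(\mathfrak a_v)=R'(\rho)$. For an edge $e=\{w,w'\}$,
$$\partial_{w'}F-\partial_wF=\partial_w\nabla_eF-(\xi_{w'}-\xi_w)\,\partial_w\partial_{w'}F .$$
Use this along paths of bounded length to replace $\partial_wF$ by $\partial_vF$ in (5.2). We get $\mathcal C_vF=\mathfrak a_v\partial_vF+\mathfrak r_v$, with
$$|\mathfrak r_v|\le C\sum_{w,e}|\partial_w\nabla_eF|+C\sum_{|A|=2}|\partial_AF|,\tag{5.5}$$
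where $w$, $e$ and $A$ range over a ball $B(v,m')$ of fixed radius.

Put $I_s^v=\int_0^s\mathfrak a_{Z_r^v}(X_r)\,dr$, which is bounded. By (5.1),
$$U_0^v-\mathbb EU_t^v=\mathbb E\big[(e^{I_t^v}-1)U_t^v\big]+\mathbb E\int_0^te^{I_s^v}\,\mathfrak r_{Z_s^v}\,ds.\tag{5.6}$$
We bound the sum over $v$ of the square of each term.

*The remainder.* By (5.4), the first sum in (5.5) contributes at most $C\int\mathfrak e_1\le CN^{-2}\mathcal N$.

For the second sum, put $U_*^A=\sup_{s\le t}|U_s^A|$. By (5.1), $|U^A_s|$ is dominated by the conditional expectation of $|U^A_t|+\int_0^t|\mathcal C_{A_r}F_r(X_r)|\,dr$. Doob's inequality, (5.3) and (5.4) give
$$\sum_{|A|=2}\mathbb E(U_*^A)^2\le C\mathcal N.$$

Let $t_{v,A}$ be the time during which $A_s\subset B(Z_s^v,m')$. Let $t_A$ be the time during which $A_s$ has diameter at most $2m'$. Then $\sum_vt_{v,A}\le Ct_A$ and $\sum_At_A\le Cn$. By Cauchy–Schwarz,
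$$\Big(\mathbb E\sum_At_{v,A}U_*^A\Big)^2\le\mathbb E\Big[\sum_At_{v,A}t_A\Big]\;\mathbb E\Big[\sum_A\frac{t_{v,A}}{t_A}(U_*^A)^2\Big].$$
The first factor involves only the stirring, so it does not depend on $v$. By the Markov property and Lemma 2.1(b), it is at most
$$\frac Cn\sum_A\mathbb Et_A^2\le C\int_0^\tau\omega\le \frac CN.$$
The second factor sums over $v$ to at most $C\mathcal N$. So the remainder contributes at most $C\mathcal N/N$.

*The exponential weight.* Since $\sum_v\mathbb E(U_t^v)^2\le\mathcal N$, it suffices to prove $\mathbb E(I_t^v)^2\le C\delta$. Expand the square as an integral over $s<s'$. The region $s'-s<\delta^2$ contributes $O(\delta^2)$. Elsewhere, condition at time $s'-\delta^2$, when $X\in\mathcal G_5$ w.o.p. by Lemma 5.3(a). It remains to show that
$$\mathbb E_{\xi'}\big[\mathfrak a_{Z^v_{\delta^2}}(X_{\delta^2})\big]=O(\delta)\qquad\text{for }\xi'\in\mathcal G_5.$$

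Given the stirring, the relevant backward trajectories meet a slow mark with probability $O(\delta^2)$. We may therefore ignore slow marks. Let $\Sigma$ be the stirring permutation at time $\delta^2$. The value at $\Sigma v+z$ is then $\xi'(\Sigma^{-1}(\Sigma v+z))$.

Sum over the value of $\Sigma v$ and use translation invariance. This shows that $(\Sigma^{-1}(\Sigma v+z)-v)_z$ has the law of $(\Sigma^{-1}z-\Sigma^{-1}0)_z$. Moreover $\Sigma^{-1}$ has the law of $\Sigma$. By Lemma 2.1(c), we may replace the points $\Sigma^{-1}z$ by independent walks, at a cost $C\log N/(N\delta)\le\delta$.

Given the walk from $0$, the values for $z\ne0$ are now independent. Their means are $\rho_*+O(\delta)$, because $\xi'\in\mathcal G_5$. The expectation is therefore $R'(\rho_*)+O(\delta)=O(\delta)$. $\square$

### 5.4. Alignment and smoothing

**Lemma 5.5 (Alignment).** *There are $C,c>0$ independent of $\tau$ such that, for $\xi\in\mathcal G_4\cap\Omega$,*
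$$|\partial^\perp P_\tau f(\xi)|^2\le(Ce^{-c\tau}+o(1))\,P_\tau\Gamma_1f(\xi).$$

*Proof.* Let $\psi$ be a unit vector with zero sum, and define $\psi_t$ by $\psi_t(Z_t^v)=\psi(v)$. Apply Lemma 5.4 to $P_1f$ with $t=\tau-1$, and use Lemma 5.1. This gives
$$\langle\psi,\partial P_\tau f(\xi)\rangle=\mathbb E\big\langle\mathbb E[\psi_t\mid X_t],\,\partial P_1f(X_t)\big\rangle+o(1)\,(P_\tau\Gamma_1f(\xi))^{1/2}.$$
So it suffices to prove $\mathbb E|\mathbb E[\psi_t\mid X_t]|^2\le e^{-ct}$.

Given $X_0,X_1,\dots,X_t$, the stirring permutations of successive unit intervals are independent. Their conditional means preserve vectors with zero sum. By iteration and Jensen's inequality, it is enough to prove that, from every initial state,
$$\mathbb E\,|\mathbb E[\psi_1\mid X_1]|^2\le1-c.\tag{5.7}$$

Fix a matching with at least $n/3$ edges and let $s=1-N^{-2}$. Call an edge $e=\{v,w\}$ of the matching *idle* if both of the following hold:

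- $X_s(v)=X_s(w)$;
- during $(s,1]$, the only marks at $v$, at $w$ or on their incident edges are stirring marks of $e$.

Idleness does not depend on the stirring marks of the matching during $(s,1]$. Reveal all marks except those of idle edges during $(s,1]$. This determines $X_1$. Each idle edge is still independently transposed with probability $\beta=(1-e^{-2})/2$. Therefore
$$\mathbb E|\mathbb E[\psi_1\mid X_1]|^2\le1-2\beta(1-\beta)\,\mathbb E\sum_{\{v,w\}\text{ idle}}(\psi_s(v)-\psi_s(w))^2.$$

Given the stirring up to time $s$, each edge of the matching is idle with probability at least $c$. Indeed, the first condition holds if each of the two backward trajectories meets exactly one slow mark, and that mark forces the value $1$. The second condition is independent of this and has probability bounded below.

Finally, by reversibility of the stirring, Lemma 2.1(a) and (2.4),
$$\mathbb E(\psi_s(v)-\psi_s(w))^2\ge K_s(\psi^2)(v)-(K_s\psi(v))^2\ge c/n.$$
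Summing over the matching proves (5.7). $\square$

From now on we write $[f]=\max_{\mathcal G_1\cap\Omega}|\partial f|$.

**Lemma 5.6 (Smoothing).** *If $f:\Omega\to[0,1]$ and $t\ge\delta^{-1/2}$, then $[P_tf]\le C\delta^{1/4}$.*

*Proof.* We may take $t=\lfloor\delta^{-1/2}\rfloor$. Start from $\xi\in\mathcal G_1$ and let $x_k^2=\mathbb E\,\Gamma_1P_{t-k}f(X_k)$. By the last inequality of Lemma 5.1 and the orthogonality of martingale increments, $\sum_{k<t}x_k^2\le C$.

By Lemma 5.3(a), w.o.p. $X_k\in\mathcal G_2$ for all $k\le t$. Lemmas 5.4 and 5.1 then give
$$x_k\le x_{k+1}+C\sqrt\delta\,x_{k+2}+N^{-\infty}.$$
Since $t\sqrt\delta\le1$, it follows that $x_0\le C\max(x_k,x_{k+1})+N^{-\infty}$ for every $k\le t-2$. Averaging over $k$ gives $x_0^2\le C/t$. $\square$

## 6. Proof of Propositions 3.1 and 3.2

### 6.1. Observables are determined by the density

For $|\rho-\rho_*|\le\delta/4$, define
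$$\Theta_\rho\xi=\rho+\chi(M(\xi))\,(\xi-M(\xi)),\qquad\chi(x)=\min\Big(\frac\rho x,\frac{1-\rho}{1-x}\Big).$$
This is a profile in $[0,1]^V$ with density exactly $\rho$. Put $\mathcal T_\rho f=(P_\tau f)\circ\Theta_\rho$, so that $\|\mathcal T_\rho f\|_\infty\le\|f\|_\infty$.

**Lemma 6.1.** *One can fix $\tau$ so that, whenever $\|f\|_\infty\le n$,*
$$[\mathcal T_\rho f]\le\tfrac14[f]+N^{-\infty}.$$
*Moreover, for $X_0=\xi\in\mathcal G_{1/4}$, we have $X_\tau\in\mathcal G_1$ w.o.p., and*
$$|P_\tau f(\xi)-\mathcal T_\rho f(\xi)|\le C[f]\sqrt n\,|M(\xi)-\rho|+N^{-\infty}.$$

*Proof.* Let $\mathcal U=\{q\in\mathcal G_3:|M(q)-\rho_*|\le\delta/3\}$, a convex set containing $\mathcal G_{1/4}$. For $q\in\mathcal U$, Hoeffding's inequality shows that $X_0\sim\nu_q$ satisfies w.o.p. $X_0\in\mathcal G_4$ and $|M(X_0)-\rho_*|\le\delta/2$. Lemma 5.3(a) and the last bound in (2.4) then give, w.o.p.,
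$$\|K_{\delta^2}X_\tau-\rho_*\|_\infty\le\big(\tfrac12+Ce^{-c\tau}+o(1)\big)\delta\le\delta$$
for large $\tau$. Here $C$ and $c$ do not depend on $\tau$.

Put $F=P_\tau f$. Since $\partial_AF(q)=\nu_q(\partial_AF)$, Lemmas 5.1 and 5.5 show that on $\mathcal U$,
$$|\partial F|+(\Gamma_2F)^{1/2}\le C_\tau[f]+N^{-\infty},\qquad|\partial^\perp F|\le(Ce^{-c\tau}+o(1))[f]+N^{-\infty}.\tag{6.1}$$
For $\xi\in\mathcal G_{1/4}$, both $\xi$ and $\Theta_\rho\xi$ lie in $\mathcal U$, and $\|\Theta_\rho\xi-\xi\|_\infty\le C|M(\xi)-\rho|$. This proves the second part of the lemma.

Now let $\xi\in\mathcal G_1\cap\Omega$ and $q=\Theta_\rho\xi$. Define $q^\pm$ by the formula for $\Theta_\rho\xi$, with $M(\xi)$ replaced by $M(\xi)\pm1/n$. Then $q,q^\pm\in\mathcal U$ and $|q^\pm-q|\le Cn^{-1/2}$.

Choose the sign according to $\xi_v$. The profile $\Theta_\rho(\xi^v)$ then differs from $q^\pm$ only in coordinate $v$, and $F$ is affine in that coordinate. Taylor's formula between $q^\pm$ and $q$ gives
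$$F(\Theta_\rho(\xi^v))-F(q)=\langle\partial F(q^\pm),\,\Theta_\rho(\xi^v)-q\rangle+O\big(n^{-1}\sup\nolimits_{\mathcal U}(\Gamma_2F)^{1/2}\big).$$
Both profiles have density $\rho$, so $\partial F$ may be replaced by $\partial^\perp F$. The scalar product is then at most $|\partial_v^\perp F(q^\pm)|+Cn^{-1/2}|\partial^\perp F(q^\pm)|$ in absolute value. Summing squares over $v$,
$$[\mathcal T_\rho f]\le C\sup\nolimits_{\mathcal U}|\partial^\perp F|+Cn^{-1/2}\sup\nolimits_{\mathcal U}(\Gamma_2F)^{1/2},$$
with $C$ independent of $\tau$. Use (6.1) and take $\tau$ large. $\square$

**Lemma 6.2.** *Let $k\ge k_0-1$ and put $D_k=|\Delta H_k|+n^{-1/2}$.*

*(a) We have $\mathcal V(X_k)\prec1/n$. For tame, translation invariant $f$,*
$$f(X_k)=\bar f(H_{k-1})+\alpha_1f^\sharp(X_{k-1})+O_\prec(n^{-1/2}).\tag{6.2}$$
*(b) We have $D_{k-1}\prec D_k$. If $\|f\|_\infty\le n$ and $[f]\le\ell$ with $\ell\ge1/n$, then*
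$$f(X_k)-f(X'_k)\prec\ell\sqrt n\,D_k.$$

*Proof.* All times used below are within $O(\log N)$ of $k$. By Lemma 5.3(b), both copies lie in $\mathcal G_{1/4}$ w.o.p. at these times.

*Step 1: iteration.* Let $f$ be as in (b), and let $j_*=\lceil\log_2n\rceil$. Take deterministic densities $\rho^{(1)},\dots,\rho^{(j_*)}\in n^{-1}\mathbb Z$ within $\delta/4$ of $\rho_*$. Put $f_0=f$ and $f_j=\mathcal T_{\rho^{(j)}}f_{j-1}$. Lemma 6.1 gives $[f_j]\le2^{-j}\ell$. Together with Lemma 5.2, it also gives
$$f_{j-1}(X_{k-(j-1)\tau})-f_j(X_{k-j\tau})\prec2^{-j}\ell\big(1+\sqrt n\,|M(X_{k-j\tau})-\rho^{(j)}|\big).$$
There are only $e^{O(\log^2N)}$ sequences $(\rho^{(j)})$. These bounds therefore hold for all of them simultaneously, and for both copies.

On the convex set $\mathcal G_{1/4}$, Hoeffding's inequality gives $|\partial f_{j_*}|\le2\ell/n$. So $f_{j_*}$ oscillates by at most $\ell$ on this set. Choose $\rho^{(j)}=M(X'_{k-j\tau})$ and sum over $j$:
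$$f(X_k)-f(X_k')\prec\ell\Big(1+\sqrt n\max_{1\le j\le j_*}|\Delta M(X_{k-j\tau})|\Big).\tag{6.3}$$

*Step 2: flatness.* Let $X'$ be a spatial translate of $X$, so that $\Delta M=0$. Take $f(\xi)=\Phi_1\xi(v)$, for which $\ell=Cn^{-1/2}$ by (2.7). Then (6.3) gives $\mathcal V(X_k)\prec1/n$. Formula (6.2) follows from this bound at time $k-1$, from (4.1), and from Lemma 5.2.

*Step 3: removing the past.* Lemma 5.2 gives $M(X_{i+1})-H_i\prec n^{-1/2}$. With $l=j_*\tau+2$, (6.3) becomes
$$f(X_k)-f(X'_k)\prec\ell\sqrt n\max_{1\le i<l}D_{k-i}.\tag{6.4}$$
Apply (6.2) to $H$ and (6.4) to $H^\sharp$. By Lemma 4.3, $\bar H'=1+O(\delta)$ within distance $\delta$ of $\rho_*$. Hence
$$D_{k-1}\le(1+C\delta)D_k+O_\prec\Big(n^{-1/2}+\alpha_1\max_{1\le i\le l}D_{k-i}\Big).$$
Put $D^{(j)}=\max_{0\le i\le jl}D_{k-i}$. Applying this inequality at $O(\log N)$ consecutive times gives
$$D^{(j)}\prec D_k+\alpha_1D^{(j+1)},\qquad 1\le j\le d.$$
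Since $D^{(d+1)}\le2$ and $\alpha_1^d\le n^{-1/2}$, we get $D^{(1)}\prec D_k$. Together with (6.4), this proves (b). $\square$

### 6.2. Conclusion

*Proof of Proposition 3.2.* Apply Lemma 6.2(b) to $P_tf$. By Lemma 5.6 we may take $\ell=C\delta^{1/4}$. $\square$

*Proof of Proposition 3.1.* Part (c) is contained in Lemma 5.3.

For (b), recall that $r_k=P_1H(X_k)-\varphi(H_k)$. Apply (4.1) to $H$ and (6.2) to $H^\sharp$:
$$r_k=(\bar H-\varphi)(H_k)+\alpha_1\overline{H^\sharp}(H_{k-1})+\alpha_1^2H^{\sharp\sharp}(X_{k-1})+O_\prec(\alpha_1n^{-1/2}+n^{-1}).$$
Each of the first three terms is $O_\prec(\alpha_2)$, and its difference between the two copies is $O_\prec(\alpha_2D_k)$. For the first two terms, this follows from Lemma 4.3 and $D_{k-1}\prec D_k$. For the third, it follows from $\alpha_1^2\le\alpha_2$ and Lemma 6.2(b). The last term is also $O_\prec(\alpha_2)$. This proves (b).

For (a), Lemma 5.1 gives $\Gamma_1H\le C/n$ on $\Omega$. All the assertions except the one on the variance now follow from Lemmas 5.2 and 5.3(b).

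To compute the variance, start from $\xi\in\mathcal G_1$. Lemma 5.4 with $f=M$ gives $\Gamma_1(P_tM-M)\le C\delta/n$ on $\mathcal G_4\cap\Omega$. By Lemmas 5.1 and 5.3(a),
$$\operatorname{Var}\,(P_tM-M)(X_s)\le C\delta/n,\qquad s,t\le1.$$
Since also $\operatorname{Var}\mathcal LM(X_s)\le C/n$, we obtain
$$\operatorname{Var}\int_0^1\mathcal LM(X_s)\,ds=2\int_0^1\operatorname{Cov}\big(\mathcal LM(X_s),\,(P_{1-s}M-M)(X_s)\big)\,ds=o(1/n).$$
Up to $o(1/n)$, the variance of $H(X_1)$ therefore equals that of the Dynkin martingale of $M$, namely
$$n^{-2}\sum_v\int_0^1\mathbb Ec_v(X_s)\,ds.$$
For fixed $s>0$, Lemma 4.1 and $\Phi_s\xi=\rho_*+O(\delta)$ give $\mathbb Ec_v(X_s)\to\nu_{\rho_*}(c_v)=\sigma^2$, uniformly in $v$ and $\xi$. Hence the variance is $(\sigma^2+o(1))/n$. $\square$

## Appendix A. Proof of Proposition 1.4

Let $\kappa=1$, $\tilde b=0$ and $\varsigma_x=2\xi_x-1$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be coordinate vectors. For an integer $L\ge2$, put
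$$E=\{\mathbf e_i,\,L\mathbf e_i:i\le3\},\qquad\Pi_l=\varsigma_{l\mathbf e_1}\varsigma_{l\mathbf e_2}\varsigma_{l\mathbf e_3}.$$
Take
$$c_\pm=\tfrac12(1\pm\phi),\qquad\phi=\frac16\sum_{z\in E}\varsigma_z+\beta Q,$$
where $Q$ is one of
$$Q_+=\Pi_1-2\Pi_L,\qquad Q_-=\Pi_L-2\Pi_1,\qquad Q_0=Q_++\varsigma_{\mathbf e_1}\varsigma_{\mathbf e_2}-\varsigma_{L\mathbf e_1}\varsigma_{L\mathbf e_2}.$$
For small $\beta>0$, the function $\phi$ is increasing, with extreme values $\pm(1-\beta)$. The rates are thus positive and attractive. Since $g_0=\frac12(\phi-\varsigma_0)$, all three models have $R(\rho)=-4\beta(\rho-\frac12)^3$ and $\sigma^2=\frac12$.

At $\beta=0$ we have $J_\rho(B)=0$ for $|B|\ge3$, and
$$J_\rho(\{x,y\})=\tfrac16\rho(1-\rho)\,\mathbf 1_{x-y\in E\cup(-E)}.$$
Let $w(z)$ be the expected time spent in $E\cup(-E)$ by the difference of two stirred particles on $\mathbb Z^d$, started at $z$. For fixed $L$, (2.3) is a polynomial in $(\beta,\rho)$, and
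$$R_1(\rho)=\frac{\beta\rho(1-\rho)}{12}\sum_{\{x,y\}}w(x-y)\,\nu_\rho(\partial_x\partial_yQ)+O(\beta^2).$$

By symmetry, $w_l:=w(l(\mathbf e_i-\mathbf e_j))$ does not depend on $i\ne j$ in $\{1,2,3\}$. We have $w_1\ge c>0$ uniformly in $L$, because $\mathbf e_1\in E$. On the other hand $w_L\to0$ as $L\to\infty$. Indeed, the starting point is at distance at least $L-1$ from $E\cup(-E)$, and Lemma 2.1(b) controls large times.

Fix $L$ with $w_1>2w_L$, and then take $\beta$ small.

- For $Q_0$, we get $h=\frac\beta{12}(w_1-w_L)+O(\beta^2)\neq0$.
- For $Q_-$, particle–hole symmetry gives $h=0$, and $\theta=\frac\beta2(w_L-2w_1)+O(\beta^2)<0$.
- For $Q_+$, again $h=0$, and $\theta=\frac\beta2(w_1-2w_L)+O(\beta^2)>0$. $\square$
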